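# Self-similar asymptotics of a Maxwell gas under arbitrary deformation: power-law tails and a freezing transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of the homoenergetic Boltzmann equation for Maxwell molecules, with or without angular cutoff, for every deformation matrix. Earlier results require a small matrix. After centring and rescaling, every non-degenerate finite-energy solution converges to a single self-similar profile. Unless the deformation is conformal, this profile has heavy tails. Under strong simple shear the small-deformation picture fails: no finite-energy profile exists, the distribution rescaled by its thermal velocity collapses to a point, and the true velocity scale is $t^{-3/(2p_*)}e^{\beta t}$ with $p_*<2$.

## 1. Introduction

### 1.1 Known results

The kinetic-type equations studied by Buraczewski, Dyszewski and Marynych [BDM] are one-dimensional caricatures of a Maxwell gas. Their asymptotics is governed by a spectral function $\mu$. As recalled in [BDM], there are three regimes, according to the position of its minimiser [BCG, BL, BBM, BKM]. Multidimensional work includes [MV] on stationary solutions and [GMX] on matrix branching random walks.

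We treat the Boltzmann equation itself, driven by a linear deformation:
$$\partial_tf-\operatorname{div}_v(Av\,f)=Q(f,f),\qquad v\in\mathbb R^d,\quad d\ge2. \tag{1}$$
Here $A$ is a real matrix and $Q$ is the collision operator for Maxwell molecules. Equation (1) describes the homoenergetic flows of Galkin and Truesdell. The basic example is simple shear, $Av=Kv_2e_1$ [GS].

For **small** $A$, James, Nota and Velázquez [JNV] constructed finite-energy self-similar solutions. Bobylev, Nota and Velázquez [BNV] proved that these attract all data with a moment of order greater than two. Kepka [Ke] removed the angular cutoff. Duan and Liu [DL] proved regularity and stability at small shear rate. The recent account of the subject in [NV] still requires smallness.

The paper [BNV] ends with two open problems: whether the profile has all moments finite, even for small $A$, and what happens to its moments under strong shear. Algebraic tails were predicted from moment calculations and simulations in [MSG], and for a grazing-collision model in [ASB].

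### 1.2 Setting

Let $S$ be the unit sphere with normalised measure. For $k\ne0$ and $\sigma\in S$, write
$$\hat k=k/|k|,\qquad \cos\theta=\hat k\cdot\sigma,\qquad k^\pm=\tfrac12(k\pm|k|\sigma).$$
Thus $k^++k^-=k$, $|k^+|=|k|\cos\frac\theta2$ and $|k^-|=|k|\sin\frac\theta2$. We abbreviate $\int_Sb(\hat k\cdot\sigma)(\cdots)\,d\sigma$ to $\int b\,(\cdots)$.

The collision kernel $b$ enters $Q$ only through $b(s)+b(-s)$, so we take $b=0$ on $[-1,0]$.

**Assumption.** We have $b\ge b_0>0$ on $(0,1)$. There is $\nu\in[0,1)$ such that $s_p:=\int b\sin^p\frac\theta2$ is finite for all $p>\nu$, and $s_\nu=\infty$ if $\nu>0$.

This covers cutoff kernels bounded below ($\nu=0$) and true Maxwell molecules ($\nu=\frac12$).

Put $B=-A^{\mathsf T}$. By Bobylev's formula, the characteristic function $\varphi_t$ of $f_t$ satisfies
$$\partial_t\varphi=Bk\cdot\nabla\varphi+\int b\,[\varphi(k^+)\varphi(k^-)-\varphi(k)]. \tag{2}$$
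A *solution* is a jointly continuous family of characteristic functions that satisfies (2) integrated along the flow $e^{tB}$, and obeys $|1-\varphi_t(k)|\le C|k|^r$ for some $r>\nu$, locally uniformly in $t$.

The function $u=1-\varphi$ satisfies $\partial_tu=Bk\cdot\nabla u+\mathcal Lu-N(u)$, where
$$\mathcal Lu=\int b\,[u(k^+)+u(k^-)-u(k)],\qquad N(u)=\int b\,u(k^+)u(k^-).$$
Let $T_t$ be the positive semigroup generated by $Bk\cdot\nabla+\mathcal L$. For $p>\nu$ define
$$\lambda(p)=\lim_{t\to\infty}\frac1t\log\max_ST_t|\cdot|^p,\qquad \mu(p)=\frac{\lambda(p)}p .$$
Section 3 shows that there is a positive $p$-homogeneous function $H_p$ with $T_tH_p=e^{t\lambda(p)}H_p$. It also shows that there is $p_*\in(\nu,\infty]$ such that $\mu'<0$ on $(\nu,p_*)$ and $\mu'>0$ on $(p_*,\infty)$. Set
$$\alpha=\min(p_*,2),\qquad\beta=\mu(\alpha),\qquad
\kappa=\begin{cases}0,&p_*>2,\\ 1/4,&p_*=2,\\ 3/(2p_*),&p_*<2.\end{cases}$$

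### 1.3 New results

**Theorem 1 (convergence).** For every matrix $A$ there is a symmetric random vector $V\not\equiv0$, with law $F$, such that the law of $e^{\beta t}V$ solves (1) and the following holds. Let $f_0$ be any probability measure of finite energy that is not a Dirac mass, and let $V_t$ have law $f_t$. Then for some $c(f_0)>0$,
$$t^{\kappa}e^{-\beta t}(V_t-\mathbb EV_t)\ \xrightarrow{\ d\ }\ c(f_0)\,V\qquad(t\to\infty).$$

1. If $p_*>2$, then $F$ has finite energy. Its dilates are the only centred non-Dirac self-similar profiles of finite energy. If $f_0$ has a moment of order greater than two, the characteristic functions converge exponentially fast, locally uniformly.
2. If $p_*\le2$, then $F$ has infinite energy and there is no non-Dirac self-similar profile of finite energy. Moreover $(V_t-\mathbb EV_t)/(\mathbb E|V_t-\mathbb EV_t|^2)^{1/2}\to0$ in probability.

**Theorem 2 (tails).** If $A+A^{\mathsf T}$ is a multiple of the identity, then $F$ is Maxwellian. Otherwise the following hold for every $k\neq0$, as $R\to\infty$, with $C>0$ independent of $k$.

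1. If $p_*>2$, there is a unique $q\in(2,\infty)$ with $\mu(q)=\mu(2)$, and $\mathbb P(|k\cdot V|>R)\sim C\,H_q(k)R^{-q}$.
2. If $p_*=2$, then $\mathbb E|V|^r$ is finite for $0<r<2$ and infinite for $r\ge2$.
3. If $p_*<2$, then $\mathbb P(|k\cdot V|>R)\sim C\,H_{p_*}(k)R^{-p_*}\log R$.

**Theorem 3 (freezing under strong shear).** Let $Av=Kv_2e_1$. For each $p\in(\nu,1)$ we have $\lambda(p)\asymp K^{p/(1+p)}$ as $K\to\infty$, and
$$p_*\to\nu\qquad(K\to\infty).$$
All three regimes occur: $p_*>2$ for small $K$, $p_*=2$ for some $K$, and $p_*<2$ for all large $K$. Also $\beta=O(K^{\nu/(1+\nu)+\varepsilon})$ for every $\varepsilon>0$, and $\beta=O(\log K)$ if $b$ is integrable.

By comparison, the classical growth rate of the temperature is $\lambda(2)\asymp K^{2/3}$ [GS]. Under strong shear the energy is therefore carried by a vanishing fraction of the molecules, and the limiting profile does not even have a first moment. We do not prove that the transition occurs at a single value of $K$.

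### 1.4 Method

In the variable $x=-\log|k|$, equation (2) is a nonlocal, complex-valued equation of KPP type, and $\kappa$ corresponds to Bramson's correction [Br]. We borrow four tools:

- the comparison inequality of [BCG, BNV];
- the Nagaev–Guivarc'h spectral method [HH];
- diffusive barriers in the spirit of [NRR];
- the Mellin approach to tails, as in [BDMM].

Two further arguments remove smallness and positivity assumptions. An invariant cone produces $H_p$ for every $A$. A reflection argument about the front (Section 5.3) gives sharp asymptotics for complex-valued solutions from an unconditioned local limit theorem.

Constants $c,C>0$ may depend on $A$, $b$, the exponents and the initial datum, but not on time or $k$.

## 2. The linearised semigroup

Let $\mathcal E$ be the space of continuous functions on $\mathbb R^d\setminus\{0\}$ bounded by $C(|k|^r+|k|^{r'})$ for some $r,r'>\nu$. Put
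$$\ell(p)=\int b\,\big(\cos^p\tfrac\theta2+\sin^p\tfrac\theta2-1\big).$$
Then $\ell(2)=0$, $\ell(4)<0$, and $\ell(p)/p\to\infty$ as $p\downarrow\nu$.

**Lemma 1.** Let $r>\nu$.

(a) $T_t$ is a semigroup of positive kernels acting on $\mathcal E$. It depends continuously on $A$ and commutes with the dilations $k\mapsto\rho k$, $\rho\ne0$. The measure $T_t(k,\cdot)$ lives on $\{|k'|\le e^{t\|A\|}|k|\}$, and
$$e^{t(\ell(r)-r\|A\|)}|k|^r\le T_t|k|^r\le e^{t(\ell(r)+r\|A\|)}|k|^r. \tag{3}$$

(b) Each characteristic function with $|1-\varphi_0|\le C|k|^r$ generates a unique solution $\varphi_t=\mathcal S_t\varphi_0$. Any two solutions satisfy
$$|\varphi_t-\tilde\varphi_t|\le T_t|\varphi_0-\tilde\varphi_0|. \tag{4}$$

(c) If $|u_0|\le M|k|^r$, then $|u_t-T_tu_0|\le C\min(M|k|^r,M^2|k|^{2r})$ for $0\le t\le1$.

(d) If $g$ is continuous and $0\le g\le\min(1-|\varphi_0|,M|k|^r)$, then $1-|\varphi_1|\ge T_1g-CM^2|k|^{2r}$.

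In (c) and (d), $C$ depends only on $A,b,r$. Both $T_t$ and $\mathcal S_t$ are limits of the corresponding objects for the kernels $b_n=\min(b,n)$.

*Proof.* **Integrable $b$.** Define $T_t$ by the Dyson series built from the damped flow $e^{-t\int b}g(e^{tB}k)$ and the positive operator $J_bg=\int b\,[g(k^+)+g(k^-)]$. The bounds in (a) follow from $|k^\pm|\le|k|$ and $\mathcal L|k|^r=\ell(r)|k|^r$.

Part (b) is proved in [BNV, §4]. Inequality (4) comes from $|zw-\tilde z\tilde w|\le|z-\tilde z|+|w-\tilde w|$ in the unit disc. If $\varphi$ solves (2) only up to a source $E_s$, the same proof adds $\int_0^tT_{t-s}|E_s|\,ds$ to the right side of (4).

Duhamel's formula reads
$$u_t=T_tu_0-\int_0^tT_{t-s}N(u_s)\,ds. \tag{5}$$
For $s\le1$, (4) gives $|u_s|\le\min(2,CM|k|^r)$. Hence $|N(u_s)|\le Cs_r\min(M|k|^r,M^2|k|^{2r})$, and (c) follows from (3).

For (d), let $\psi_t$ solve (2) with datum $1-g$. The Wild series has positive coefficients, so $|\varphi_t|\le\psi_t\le1$. Formula (5) for $1-\psi$ first gives $0\le1-\psi_s\le T_sg$, and then gives (d).

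**General $b$.** The preceding constants are uniform over the kernels $b_n$. Put $\varepsilon_n(r)=\int(b-b_n)\sin^r\frac\theta2$, which tends to zero.

Let $Dg=|k||\nabla g|$. This is the supremum of $|Xk\cdot\nabla g|$ over matrices $X=sI+\Omega$ with $\Omega$ skew and $\|X\|\le1$. Since $J_{b_n}$ commutes with rotations and dilations, $DJ_{b_n}g\le J_{b_n}Dg$. Also $D(g\circ e^{tB})\le e^{2t\|A\|}(Dg)\circ e^{tB}$. Summing the Dyson series gives
$$DT^n_tg\le e^{2t\|A\|}T^n_tDg.$$
For $g\in C_c^1(\mathbb R^d\setminus\{0\})$, (3) with $r=1$ now shows that $T_t^ng$ is Lipschitz, uniformly in $n$ and for bounded $t$.

Since $|k^+-k|=|k^-|$, we get $|(\mathcal L_m-\mathcal L_n)T^n_sg|\le C\varepsilon_n(1)|k|$ for $m\ge n$. Duhamel's formula gives $|T^m_tg-T^n_tg|\le C\varepsilon_n(1)|k|$. In the same way, replacing $A$ by $A'$ changes $T^n_tg$ by at most $C\|A-A'\||k|$. Because (3) holds for all $r>\nu$, approximation extends the convergence to every $g\in\mathcal E$, in a supremum norm with weight $|k|^r+|k|^{r'}$. This proves (a).

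Every solution has locally bounded moments of some order $r'\in(\nu,1]$. Therefore
$$|\varphi_t(k^+)\varphi_t(k^-)-\varphi_t(k)|\le2\,\mathbb E|1-e^{-ik^-\cdot V_t}|\le C|k^-|^{r'}.$$
A solution for $b$, or for $b_m$ with $m\ge n$, thus solves the $b_n$-equation up to a source $O(\varepsilon_n(r')|k|^{r'})$. By (3) and (4), this bound is uniform in $m$. Hence the cutoff solutions converge, their limit solves (2), and every solution equals this limit. The inequalities pass to the limit. ∎

**Lemma 2.** (a) There are $t_0,c>0$ such that, for all $|k|=1$, the measure $T_{t_0}(k,\cdot)$ dominates $c$ times Lebesgue measure on $\{\frac1{30}\le|k'|\le\frac1{20}\}$.

(b) If $e\cdot Be>0$ for some $e\in S$, then $\lambda(p)\to\infty$ as $p\to\infty$.

*Proof.* We work with $b_n$, $n\geq b_0$, and obtain bounds uniform in $n$. Put $\Pi_\omega k=(k\cdot\omega)\omega$ and
$$Jg(k)=b_0\int_Sg(k^+)\,d\sigma=c\int_Sg(\Pi_\omega k)\,|\hat k\cdot\omega|^{d-2}\,d\omega .$$
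Let $Z_t$ be the Markov semigroup that follows the flow $e^{tB}$ and jumps from $k$ to $k^+$ at rate $(b_n-b_0)_+\,d\sigma$. Dropping positive terms from the Dyson series gives, for each $j$,
$$T^n_t\ge e^{-b_0t}\int_{\tau_0+\dots+\tau_j=t}Z_{\tau_0}JZ_{\tau_1}\cdots JZ_{\tau_j}. \tag{6}$$

The sum of the jump angles of $Z$ over unit time is dominated by a driftless subordinator, because $s_1<\infty$. For each $\varepsilon>0$ it is therefore at most $\varepsilon$ with probability bounded below uniformly in $n$.

Near any given nonzero point, choose a smooth orthonormal frame of $k^\perp$. A jump with prescribed angle $\theta$ and prescribed azimuth in this frame is a map at $C^1$-distance $O(\theta)$ from the identity. So, with probability bounded below, the motion over a short time $t$ is locally a random map at $C^1$-distance $O(t+\varepsilon)$ from the identity.

(a) Fix $\bar k\in S$ and $k'=\rho\omega_3$ in the annulus, with $\omega_3\in S$. Choose $\omega_1\in S$ at angle $\pi/4$ from $\bar k$ and at angle at most $3\pi/4$ from $\omega_3$. The only positive critical value of $\omega\mapsto(\omega_1\cdot\omega)(\omega\cdot\omega_3)$ on $S$ is its maximum, $(1+\omega_1\cdot\omega_3)/2>\sqrt2\rho$. This function therefore equals $\sqrt2\rho$ at a regular point $\omega_2$.

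It follows that $(\omega_2,\omega_3)\mapsto\Pi_{\omega_3}\Pi_{\omega_2}\Pi_{\omega_1}\bar k$ is a submersion at this point, with value $k'$. By the inverse function theorem, every sufficiently $C^1$-close map sends surface measure to a measure that dominates a fixed multiple of Lebesgue measure on a fixed neighbourhood of $k'$.

Apply this in (6) with $j=3$, conditionally on the first projection and on the jump data of $Z$. For small $t$ and $k$ near $\bar k$, we obtain $T^n_t(k,\cdot)\ge ct^3\,\mathrm{Leb}$ near $k'$. Compactness proves (a).

(b) Choose $t\le1$ and $\delta>0$ with $e\cdot e^{tB}e>1+2\delta$. Use (6) with $j=1$, with $\tau_1$ and the total jump angle small, and with $\omega$ near $e$. For a small cap $O$ around $e$ we get
$$T_t\big(k,\{k':\hat k'\in O,\ |k'|\ge(1+\delta)|k|\}\big)\ge c\qquad(\hat k\in O).$$
Iteration gives $e^{t\lambda(p)}\ge c(1+\delta)^p$, with $c$ independent of $p$. ∎

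In Sections 3–6 we change the unit of time so that $t_0=1$.

## 3. Spectral theory

Fix $p>\nu$. We use the coordinates $k=e^{-x}\omega$, with $\omega\in S$ and $x\in\mathbb R$.

### 3.1 The eigenfunction

Let $\mathcal C_p$ be the cone of functions $k\mapsto\int_S|k\cdot v|^p\,m(dv)$, where $m$ is a finite positive measure. Its base $\{g\in\mathcal C_p:\int_Sg=1\}$ is convex and compact in $C(S)$.

The reflection exchanging $\hat k$ and $\hat v$ gives Bobylev's identity
$$\int_Sb(\hat k\cdot\sigma)|k^\pm\cdot v|^p\,d\sigma=\int_Sb(\hat v\cdot\sigma)|k\cdot v^\pm|^p\,d\sigma .$$
So $J_{b_n}$ preserves $\mathcal C_p$. The flow also preserves it, and hence so does $T_t$.

Schauder's theorem, applied to $g\mapsto T_1g/\int_ST_1g$, gives an eigenfunction $H_p\in\mathcal C_p$ of $T_1$. It is even, and it is strictly positive by Lemma 2(a). Its eigenvalue is therefore $e^{\lambda(p)}$. Note that $H_2$ is a positive definite quadratic form.

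The kernel
$$Pg=e^{-\lambda(p)}\,T_1(H_pg)/H_p$$
is Markov and commutes with translations in $x$. Let $(\omega_n,X_n)$ be its chain, with law $\mathbf P_k$ and expectation $\mathbf E_k$. By Lemma 1(a), the increments of $X$ are bounded below and have a uniformly bounded exponential moment. By Lemma 2(a),
$$P=\varepsilon_0U+(1-\varepsilon_0)P',\qquad Ug(\omega,x)=\iint g(\omega',x+x')\,\zeta(x')\,dx'\,d\omega'. \tag{7}$$
Here $0<\varepsilon_0<1$, $P'$ is Markov, and $\zeta$ is a smooth compactly supported probability density.

By Doeblin's theorem, $(\omega_n)$ is uniformly ergodic. Its stationary law $\pi_0$ dominates $\varepsilon_0\,d\omega$ and is invariant under $\omega\mapsto-\omega$. In particular the eigenvalue of $H_p$ is simple. Since $T_t$ commutes with $T_1$, we get $T_tH_p=e^{t\lambda(p)}H_p$. For continuous $p$-homogeneous $g$,
$$e^{-t\lambda(p)}T_tg=\pi_0(g/H_p)\,H_p+O(e^{-ct}|k|^p). \tag{8}$$

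### 3.2 Perturbation and convexity

Define $P_z$ on $C(S)$ by $P(e^{-zx}h)=e^{-zx}P_zh$. This family is holomorphic for $\Re z>\nu-p$. For small $|z|$, perturbation theory of a simple eigenvalue gives
$$P_z^n=e^{n(\lambda(p+z)-\lambda(p))}\,h_z\otimes\pi_z+O(e^{-cn}). \tag{9}$$
The right and left eigenvectors $h_z,\pi_z$ are holomorphic, and $h_0=1$. For real $z$ the leading eigenvalue is the spectral radius, so (9) extends $\lambda$ analytically. By (7), for real $\xi\ne0$,
$$\|P_{i\xi}\|\le1-\varepsilon_0+\varepsilon_0|\hat\zeta(\xi)|<1. \tag{10}$$

Put $y=x-\partial_z\log h_z(\omega)|_{z=0}$ and $\chi=\partial_z^2\log h_z|_{z=0}$. Both $y-x$ and $\chi$ are bounded. Let $Y$ be the increment of $y$ in one step. Differentiating the eigenvalue equation twice gives
$$\mathbf E_kY=-\lambda'(p),\qquad \operatorname{Var}_kY+P\chi-\chi=\lambda''(p). \tag{11}$$
By (7), the variance is bounded below by a positive constant. Integrating against $\pi_0$ gives $\lambda''(p)>0$.

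Thus $p^2\mu'(p)=p\lambda'(p)-\lambda(p)$ is strictly increasing. By (3), $\mu(p)\to\infty$ as $p\downarrow\nu$. This proves the existence of $p_*$.

### 3.3 A local limit formula

For continuous $g$ put
$$\|g\|=\sup|g|+\int\sup_\omega|g(\omega,x)|\,dx,\qquad m_\xi(g)=\pi_{i\xi}\Big(\int g(\cdot,x)e^{i\xi x}dx\Big).$$
Let $\psi(\xi)=\lambda(p+i\xi)-\lambda(p)$. Then $m_\xi(Pg)=e^{\psi(\xi)}m_\xi(g)$ for small $\xi$.

**Lemma 3.** For every sufficiently small $\delta>0$, uniformly in $n\ge0$, $\omega$ and $x$,
$$P^ng(\omega,x)=\frac1{2\pi}\int_{-\delta}^\delta e^{n\psi(\xi)-i\xi x}h_{i\xi}(\omega)\,m_\xi(g)\,d\xi+O(e^{-cn}\|g\|).$$

*Proof.* By (7),
$$P^n=(1-\varepsilon_0)^nP'^n+\sum_{j<n}(1-\varepsilon_0)^jP'^j\,\varepsilon_0U\,P^{n-1-j}.$$
The first term contributes $O(e^{-cn}\sup|g|)$. For $|\xi|\ge\delta$, the Fourier multiplier of the sum has norm at most $n|\hat\zeta(\xi)|e^{-c(n-1)}$ by (10), and this is integrable in $\xi$. For $|\xi|<\delta$, the multiplier is $P_{i\xi}^n+O(e^{-cn})$. Fourier inversion and (9) finish the proof. ∎

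### 3.4 Reductions

If $\varphi_t$ is a solution, so is $\varphi_t(k)\exp(ik\cdot e^{-tA}v_0)$. We may therefore assume that $f_0$ is centred.

Put $\Sigma(k)=\frac12\mathbb E(k\cdot V_0)^2$, which is not identically zero. Then $|u_0|\le C|k|^2$ and $u_0=\Sigma+o(|k|^2)$. By Lemma 1(c), $u_t=T_t\Sigma+o(|k|^2)$. So $V_t$ is centred, and by (8),
$$\mathbb E|V_t|^2\sim Ce^{t\lambda(2)}. \tag{12}$$

Replacing $A$ by $A+\beta I$ replaces $V_t$ by $e^{-\beta t}V_t$ and $\lambda(p)$ by $\lambda(p)-\beta p$. **In Sections 4–6 we assume $\beta=0$**, so that $\lambda(\alpha)=0$. We write $H=H_\alpha$. Unless stated otherwise, $P$ and $\pi_0$ correspond to $p=\alpha$.

## 4. Convergence when $p_*>2$

Choose $r\in(2,3]$ with $\lambda(r)<0$. By (4) and (8), $|u_t|\le C|k|^2$ for all $t$. By Lemma 1(c), each time step of length at most one has nonlinear error at most $C|k|^r$. Summing these errors gives
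$$|u_t-T_tu_0|\le C\sum_{j\ge0}e^{j\lambda(r)}|k|^r\le C|k|^r.$$

For every $\varepsilon>0$ we have $|u_0-\Sigma|\le\varepsilon|k|^2+C_\varepsilon|k|^r$. With $c_\star=\pi_0(\Sigma/H)>0$, formula (8) yields
$$|u_t-c_\star H|\le C(\varepsilon+e^{-ct})|k|^2+C_\varepsilon|k|^r.$$
Let $\tilde u$ be any solution of the same kind with the same $c_\star$, possibly $u$ itself. For $t,t'\ge2s$,
$$|u_t-\tilde u_{t'}|\le T_s|u_{t-s}-\tilde u_{t'-s}|\le C(\varepsilon+e^{-cs})|k|^2+C_\varepsilon e^{s\lambda(r)}|k|^r.$$

Hence $\varphi_t$ converges to a characteristic function $\Phi$ that depends only on $c_\star$, and $1-\Phi=c_\star H+o(|k|^2)$. It is stationary, by (4) and dominated convergence.

Reflecting the datum preserves $c_\star$, so $\Phi$ is even. Dilating the datum by $\rho$ multiplies $c_\star$ by $\rho^2$, so all limits are dilates of the one with $c_\star=1$. We call its law $F$.

If $f_0$ has a moment of order greater than two, decrease $r$ so that $\mathbb E|V_0|^r<\infty$. We can then take $\varepsilon=0$, which gives the exponential rate.

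## 5. Convergence when $p_*\le2$

Now $\lambda(\alpha)=\lambda'(\alpha)=0$, so $y$ is a martingale along the chain by (11). Put
$$\Lambda=\lambda''(\alpha),\qquad\gamma=\alpha\kappa,\qquad a_n=-\kappa\log(1+n),\qquad w_n=u_n/H.$$
Thus $\gamma=\frac12$ if $p_*=2$ and $\gamma=\frac32$ if $p_*<2$. Also $e^{\alpha a_n}=(1+n)^{-\gamma}$.

**Proposition 4.** We have
$$|w_n(\omega,x)|\le C(1+n)^{-\gamma}\big(1+(x-a_n)_+\big). \tag{13}$$
Moreover, there is $c_\star>0$ such that for $x\ge0$,
$$\limsup_{n\to\infty}\big|n^\gamma w_n(\omega,a_n+x)-c_\star x\big|\le C\log(2+x). \tag{14}$$

We prove this in Sections 5.1–5.3.

### 5.1 Killing the chain

Let $\tau_a=\inf\{n\ge0:X_n\le a\}$. We claim that
$$\mathbf P_k(\tau_a>n)\le C\,\frac{1+(x-a)_+}{\sqrt{1+n}},\qquad \mathbf E_k[X_n-a;\tau_a>n]\le(x-a)_++C. \tag{15}$$
We may assume $x>a$. The second bound follows by optional stopping for $y$, since downward steps are bounded.

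For the first, take a small $z>0$ and stop the martingale $e^{-zX_n}h_z(\omega_n)e^{-n\lambda(\alpha+z)}$, which is bounded up to $\tau_a$. Since $h_z=e^{O(z)}$, this gives $\mathbf E_ke^{-\tau_a\lambda(\alpha+z)}\ge e^{-z(x-a+C)}$. Therefore
$$\big(1-e^{-n\lambda(\alpha+z)}\big)\,\mathbf P_k(\tau_a>n)\le z(x-a+C).$$
Take $z=n^{-1/2}$ for large $n$, and use $\lambda(\alpha+z)\sim\Lambda z^2/2$.

For any two solutions, $v_n=|\varphi_n-\tilde\varphi_n|/H$ satisfies $v_{n+1}\le Pv_n$ and $v_n\le Ce^{\alpha x}$. Stopping at $\tau_a$ gives
$$v_{m+n}(k)\le\mathbf E_k[v_m(\omega_n,X_n);\tau_a>n]+Ce^{\alpha a}. \tag{16}$$
This applies to $v_n=|w_n|$, by taking $\tilde\varphi\equiv1$.

If $p_*=2$, then $w_0$ is bounded. In that case (13) follows from (15) and (16) with $m=0$ and $a=a_n$.

### 5.2 Barriers when $p_*<2$

Let $\Theta(\eta)=(1+\eta^2)^{-2}$ and $\Psi(\eta)=\eta e^{-\eta^2/2}$. In this subsection $\eta=y/\sqrt{\Lambda n}$.

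**Lemma 5.** If $p_*<2$, then for all large $n$,
$$|w_n|\le\frac Cn\,\Theta(\eta)\ \text{ everywhere},\qquad \Re w_n\ge\frac cn\ \text{ for }1\le\eta\le2.$$

*Proof.* **Construction.** Let $f$ be smooth with $|f^{(j)}(\eta)|\le C(1+|\eta|)^{-4-j}$ for $j\le3$. Put
$$G(t,y)=t^{-s}f(y/\sqrt{\Lambda t}),\qquad [f]^s_n=G(n,y)+\tfrac12\chi(\omega)G_{yy}(n,y).$$
Use Taylor's formula, (11), and the bound $\Theta(\eta+h)\le C(1+|h|)^4\Theta(\eta)$. They give
$$P[f]_n^s=[f]^s_n+\tfrac\Lambda2G_{yy}+O(n^{-s-3/2}\Theta).$$
Expanding also in time, we obtain
$$[f]^s_{n+1}-P[f]^s_n=n^{-s-1}\mathcal A_sf+O(n^{-s-3/2}\Theta),\qquad \mathcal A_sf=-sf-\tfrac12\eta f'-\tfrac12f''.$$

Direct calculation shows that
$$\mathcal A_1\Psi=0,\qquad\mathcal A_{5/4}(\Theta-M\Psi)=\Big(\frac34-\frac{12\eta^2}{(1+\eta^2)^2}\Big)\Theta+\frac M4\Psi .$$
Choose $M$ large and then $\eta_0>0$ small, so that the last expression is at least $\Theta/2$ on $[-\eta_0,\infty)$. Define
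$$W_n^\pm=[\Psi]^1_n\pm[\Theta-M\Psi]^{5/4}_n .$$
For $n\ge n_0$, with $n_0$ large,
$$\pm(W^\pm_{n+1}-PW_n^\pm)\ge\tfrac14n^{-9/4}\Theta\qquad(y\ge-n^{1/8}). \tag{17}$$

Uniformly in $k$,
$$W_n^\pm=n^{-1}(1\mp Mn^{-1/4})\Psi\pm n^{-5/4}(1+o(1))\Theta.$$
After increasing $n_0$, we thus have $W_n^+\ge\frac12n^{-5/4}\Theta$ for $y\ge-2n^{1/8}$. We also have $W_n^-\le0$ for $y\le2n^{1/8}$ and, for each $n$, for all sufficiently large $y$.

**Upper bound.** We show that $|w_n|\le C_0W_n^+$ on $\{y\ge-2n^{1/8}\}$ for $n\ge n_0$. Since $\alpha<2$, we have $|w_{n_0}|\le Ce^{-c|x|}$. So the claim holds at $n_0$ for some $C_0\ge1$.

Suppose it holds at $n$. From $y\ge-n^{1/8}$, one step of the chain stays in $\{y\ge-2n^{1/8}\}$. At such points
$$|w_{n+1}|\le P|w_n|\le C_0PW_n^+\le C_0W^+_{n+1}.$$
On the remaining strip $-2(n+1)^{1/8}\le y<-n^{1/8}$, we have $|w_{n+1}|\le Ce^{-\alpha n^{1/8}}\le W^+_{n+1}$. This completes the induction. For $y<-2n^{1/8}$, the bound $|w_n|\le Ce^{\alpha x}$ suffices.

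**Lower bound.** Let $\varrho_n=(1-|\varphi_n|)/H$, so that $0\le\varrho_n\le\Re w_n$. Since $f_0$ is not a Dirac mass, $\{|\varphi_0|=1\}$ is a proper closed subgroup of $\mathbb R^d$. Hence $\varrho_0>0$ almost everywhere.

Apply Lemma 1(d) to $\varepsilon\min(1-|\varphi_0|,|k|^\alpha)$. The linear term is positive by Lemma 2(a), and the error is $O(\varepsilon^2)$. So $\varrho_1>0$ everywhere, and likewise $\varrho_n>0$ for all $n\geq1$.

Since $(W^-_{n_0})_+$ has compact support, $\varrho_{n_0}\ge\varepsilon W^-_{n_0}$ for some $\varepsilon\in(0,1]$. Suppose that $\varrho_n\ge\varepsilon W_n^-$. Lemma 1(d) with $g=\varepsilon H(W_n^-)_+$ gives
$$\varrho_{n+1}\ge\varepsilon PW_n^--C\varepsilon^2e^{-\alpha y}.$$
For $y\ge n^{1/8}$, the margin in (17) absorbs the last term, provided $n_0$ was chosen large. This choice does not depend on $\varepsilon$. For $y<n^{1/8}$ we have $W^-_{n+1}\le0$. Hence $\varrho_n\ge\varepsilon W^-_n$ for all $n\ge n_0$, which gives the lower bound. ∎

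Apply (16) between times $\lfloor n/2\rfloor$ and $n$, with $a=a_n$. Lemma 5 and (15) then give (13) for $p_*<2$.

### 5.3 Reflection about the front

By (13) and $|u_n|\le2$,
$$|u_n(k)|\le C_r(e^{a_n}|k|)^r\qquad(0<r<\alpha). \tag{18}$$
Use Lemma 1(c) with $\max(\nu,\alpha/2)<r<\alpha$. It shows that $R_n=w_{n+1}-Pw_n$ is localised near $a_n$:
$$|R_n(\omega,x)|\le C(1+n)^{-\gamma}e^{-c|x-a_n|}. \tag{19}$$

For $x\ge0$ define
$$\Delta_{a,x}g(\omega)=g(\omega,a+x)-g(\omega,a-x).$$
By (13), $|w_n(\omega,a_n-x)|\le Cn^{-\gamma}$. So it suffices to prove (14) with $\Delta_{a_n,x}w_n$ in place of $w_n(\omega,a_n+x)$.

The advantage of this difference is that a source near $a$ spreads symmetrically to leading order, and so nearly cancels. Indeed, Lemma 3 gives
$$\Delta_{a,x}P^ng=\frac1{\pi i}\int_{-\delta}^\delta\sin(\xi x)\,e^{n\psi(\xi)}e^{-i\xi a}h_{i\xi}\,m_\xi(g)\,d\xi+O(e^{-cn}\|g\|). \tag{20}$$
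Since $\psi(\xi)=-\Lambda\xi^2/2+O(|\xi|^3)$, for small $\delta$ we have
$$e^{n\psi(\xi)}=e^{-n\Lambda\xi^2/2}+O(|\xi|e^{-cn\xi^2}). \tag{21}$$

Suppose that $|g(\omega,x')|\le e^{-c|x'-a'|}$. Then
$$e^{-i\xi a}h_{i\xi}\,m_\xi(g)=m_0(g)+O\big((1+|a-a'|)|\xi|\big).$$
The leading term of the integrand in (20) is odd in $\xi$ and integrates to zero. Hence
$$|\Delta_{a,x}P^ng|\le C(1+|a-a'|)I_n(x)+Ce^{-cn},\qquad I_n(x)=\int_{-\delta}^\delta|\xi\sin(\xi x)|e^{-cn\xi^2}d\xi. \tag{22}$$
These integrals satisfy
$$I_n(x)\le Cxn^{-3/2},\qquad\sum_{n\ge0}I_n(x)\le C\int_{-\delta}^\delta\frac{|\sin\xi x|}{|\xi|}\,d\xi\le C\log(2+x).$$

Take $m=0$ if $p_*=2$, and $m=\lfloor\sqrt n\rfloor$ if $p_*<2$. Write
$$w_n=P^{n-m}w_m+\sum_{j=m}^{n-1}P^{n-1-j}R_j$$
and apply $\Delta_{a_n,x}$, with $x$ fixed. We estimate the sum by (19) and (22).

- For $j\ge n/2$ we have $|a_n-a_j|\le C$. These terms contribute at most $Cn^{-\gamma}\log(2+x)$.
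- The terms with $j<n/2$ contribute at most $C(1+x)n^{-3/2}\log n\sum_{m\le j<n/2}(1+j)^{-\gamma}$. This is $o(n^{-\gamma})$ in both cases.

So (14) follows once we show that
$$n^\gamma\Delta_{a_n,x}P^{n-m}w_m\to c_\star x,\qquad c_\star>0. \tag{23}$$

**The case $p_*<2$.** Put $M_j(\xi)=m_\xi(w_j)$. By Lemma 5,
$$|\partial_\xi^lM_j(\xi)|\le Cj^{(l-1)/2}\qquad(l=0,1,2).$$
We have $M_{j+1}=e^\psi M_j+m_\xi(R_j)$ and $\psi(0)=\psi'(0)=0$. By (19), it follows that
$$M_{j+1}'(0)-M_j'(0)=O(j^{-3/2}\log j).$$
Thus $M_j'(0)$ converges, say to $ic_0$. The term involving the derivative of $\pi_{i\xi}$ is $O(j^{-1/2})$, so
$$c_0=\lim_{j\to\infty}\int x'\,\pi_0(w_j(\cdot,x'))\,dx'.$$

This number is real, because $w_j(-k)=\overline{w_j(k)}$ and $\pi_0$ is symmetric. The integral over $x'<0$ tends to zero, since $|w_j|\le C\min(1/j,e^{\alpha x'})$. On $x'>0$ we have $\Re w_j\ge0$, and the lower bound of Lemma 5 gives $c_0>0$.

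Recall that $m=\lfloor\sqrt n\rfloor$ and $a_n=O(\log n)$. Taylor's formula gives
$$e^{-i\xi a_n}h_{i\xi}M_m(\xi)=M_m(0)+i(c_0+o(1))\xi+O(n^{1/4}\xi^2).$$
Insert this in (20). By (21), the constant term contributes $O(n^{-1/4}I_{n-m}(x))=O(n^{-7/4})$. The remainder also contributes $O(n^{-7/4})$. The linear term gives (23), with $c_\star=\sqrt{2/\pi}\,\Lambda^{-3/2}c_0$.

**The case $p_*=2$, Gaussian data.** Suppose that $\varphi_0=e^{-\Sigma}$. Then $w_0$ converges exponentially to $\Sigma/H$ as $x'\to+\infty$, and to $0$ as $x'\to-\infty$. Hence
$$g(\omega,x')=w_0(\omega,x'+x)-w_0(\omega,x'-x)$$
decays exponentially in $|x'|$, and $m_0(g)=2x\,\pi_0(\Sigma/H)$. By Lemma 3,
$$\Delta_{a_n,x}P^nw_0=P^ng(\omega,a_n)=\frac{m_0(g)+o(1)}{\sqrt{2\pi\Lambda n}}.$$
This is (23).

**The case $p_*=2$, general data.** Let $\tilde w_n$ correspond to the Gaussian datum with the same $\Sigma$. For each $\varepsilon>0$ there is $x_\varepsilon$ such that $|w_0-\tilde w_0|\le\varepsilon+C\mathbf 1_{\{x'\le x_\varepsilon\}}$.

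Use (16) at $k=(\omega,a_n+x)$, with $a=a_n-L$. By the Markov property,
$$\mathbf P_k(\tau_a>n,\,X_n\le x_\varepsilon)\le\mathbf P_k(\tau_a>\lfloor n/2\rfloor)\,\sup_{k'}\mathbf P_{k'}(a\le X_{\lceil n/2\rceil}\le x_\varepsilon).$$
By (15) and Lemma 3, this is $O(n^{-1}\log n)$. Therefore
$$\limsup_{n\to\infty}\sqrt n\,|w_n-\tilde w_n|(\omega,a_n+x)\le C\varepsilon(1+x+L)+Ce^{-2L}.$$
Let $\varepsilon\to0$ and then $L\to\infty$. This transfers (14) from $\tilde w$ to $w$, and completes the proof of Proposition 4. ∎

### 5.4 Identification of the limit

Let $\Phi_n(k)=\varphi_n(e^{-a_n}k)$, the characteristic function of $(1+n)^\kappa V_n$. By (18), these laws are tight.

Fix $r\in(\nu,\alpha)$. By (18) again, a convergent subsequence also converges in the metric $\sup|\Phi-\tilde\Phi|/|k|^r$. In this metric, $\mathcal S_t$ is Lipschitz, uniformly for bounded $t$. By Proposition 4, every limit point $\Phi$ satisfies
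$$\Big|\frac{1-\Phi}H-c_\star x_+\Big|\le C\log(2+x_+). \tag{24}$$
Since $a_n-a_{n-j}\to0$ for fixed $j$, each limit point is the image under $\mathcal S_j$ of another limit point.

**Claim.** Suppose that, for every $j$, both $\Phi$ and $\tilde\Phi$ are images under $\mathcal S_j$ of characteristic functions satisfying (24), with $C$ independent of $j$. Then $\Phi=\tilde\Phi$.

Indeed, the two preimages differ by at most $(\varepsilon x_++C_\varepsilon)H$. By (15) and (16) with $a=-L$,
$$|\Phi-\tilde\Phi|/H\le\varepsilon(|x|+L+C)+C_\varepsilon\mathbf P_k(\tau_{-L}>j)+Ce^{-\alpha L}.$$
Let $j\to\infty$, then $\varepsilon\to0$, then $L\to\infty$. This proves the claim.

Hence $\Phi_n$ converges to some $\Phi$ with $\mathcal S_1\Phi=\Phi$.

Now let $0\le s\le1$. Lemma 1(c) gives $1-\mathcal S_s\Phi=T_s(1-\Phi)+O(H)$. The Markov kernel $g\mapsto T_s(Hg)/H$ has bounded mean absolute displacement in $x$, by (3). The functions $x_+$ and $\log(2+x_+)$ are Lipschitz. So $\mathcal S_s\Phi$ satisfies (24), with a larger $C$. It is also fixed by $\mathcal S_1$, and the claim gives $\mathcal S_s\Phi=\Phi$.

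Consequently $\mathcal S_s\Phi_n\to\Phi$ uniformly in $s\in[0,1]$. This is the convergence of $t^\kappa V_t$ along real times.

The claim also shows that $\Phi$ is even and is determined by $c_\star$. The function $\Phi(\rho\,\cdot)$ is stationary and satisfies (24) with constant $\rho^\alpha c_\star$. All limits are therefore dilates of one law $F$, which we normalise by
$$1-\hat F(k)\sim H(k)\log(1/|k|)\qquad(k\to0). \tag{25}$$

### 5.5 End of the proof of Theorem 1

If $p_*\le2$, then (25) shows that $F$ has infinite energy. In this case $\beta\le\mu(2)$ and $\kappa>0$, so the collapse on the thermal scale follows from (12).

Finally, let $p_*$ be arbitrary, and suppose that $e^{\beta't}V'$ gives a non-Dirac self-similar solution of finite energy. Centring preserves this property. The convergence just proved gives
$$t^\kappa e^{(\beta'-\beta)t}(V'-\mathbb EV')\xrightarrow{\ d\ }cV.$$
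This forces $\kappa=0$, $\beta'=\beta$ and $V'-\mathbb EV'\overset d=cV$. ∎

## 6. Proof of Theorem 2

If $A+A^{\mathsf T}$ is scalar, then $e^{-tA}$ is a similarity, and a Maxwellian evolves self-similarly. By Theorem 1, $F$ is Maxwellian.

Part 2 follows from (25), since for $0<r<2$ we have $\mathbb E|V|^r=c_{d,r}\int(1-\hat F(k))|k|^{-d-r}dk$.

Part 3 follows from (25) and Pitman's theorem [BGT, Theorem 8.1.10]. That theorem concerns a symmetric real random variable $X$, an exponent $0<\alpha<2$ and a slowly varying function $L$. If $1-\mathbb Ee^{i\rho X}\sim\rho^\alpha L(1/\rho)$ as $\rho\downarrow0$, then
$$\mathbb P(|X|>R)\sim\tfrac2\pi\Gamma(\alpha)\sin(\tfrac{\pi\alpha}2)\,R^{-\alpha}L(R).$$

It remains to prove part 1. Here $\lambda(2)=0$, $\lambda'(2)<0$, and $B+B^{\mathsf T}\ne0$.

**Existence of $q$.** Since $\mathcal L|k|^2=0$,
$$T_1|k|^2-|k|^2=2\int_0^1T_s(k\cdot Bk)\,ds.$$
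By (8), the functional $g\mapsto\pi_0(g/H)$ on $2$-homogeneous functions is invariant under $T_s$. Hence $\pi_0(k\cdot Bk/H)=0$. Since $\pi_0$ has full support, the nonzero form $k\cdot Bk$ is positive somewhere.

By Lemma 2(b) and strict convexity, $\lambda$ has exactly one zero $q>2$. Moreover $\lambda<0$ on $(2,q)$ and $\lambda'(q)>0$.

**Moments below $q$.** Start from a centred Gaussian with $c_\star=1$. For $r=\Re z\ge2$, put $\mathcal M_z(t,k)=\mathbb E|k\cdot V_t|^z$ and
$$\mathcal D_z(t,k)=\int b\;\mathbb E\big[|k^+\!\cdot V_t+k^-\!\cdot V_t'|^z-|k^+\!\cdot V_t|^z-|k^-\!\cdot V_t'|^z\big],$$
where $V_t'$ is an independent copy of $V_t$. The elementary inequality
$$\big||a+a'|^z-|a|^z-|a'|^z\big|\le C_z(|a|^{r-1}|a'|+|a||a'|^{r-1})$$
holds with $C_z$ locally bounded. It gives
$$|\mathcal D_z(t,k)|\le C_zs_1|k|^r\,\mathbb E|V_t|^{r-1}\,\mathbb E|V_t|. \tag{26}$$

For the kernel $b_n$, all moments are locally bounded in time. Indeed, the Wild expansion bounds $|V_t|$ by $e^{t\|A\|}$ times a sum of geometrically many copies of $|V_0|$. Reading (2) as an equation for the law of $k\cdot V_t$, we obtain
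$$\mathcal M_z(t)=T_t\mathcal M_z(0)+\int_0^tT_{t-s}\mathcal D_z(s)\,ds. \tag{27}$$
By (26), (27) and induction on the order, every moment is bounded uniformly in $n$ on bounded time intervals. So (27) also holds for $b$.

The second moment is bounded for all time, and $\lambda<0$ on $(2,q)$. The same induction, now using (8), gives $\sup_t\mathbb E|V_t|^r<\infty$ for every $r<q$.

Use (27) between times $t$ and $t+1$, and let $t\to\infty$. By uniform integrability, the corresponding quantities for $V$ satisfy
$$\mathcal M_z=T_1\mathcal M_z+\mathcal G_z,\qquad\mathcal G_z=\int_0^1T_s\mathcal D_z\,ds\qquad(2<\Re z<q). \tag{28}$$

**The pole at $q$.** By (26), $\mathcal G_z|_S$ is holomorphic for $2<\Re z<q+1$. When $aa'\ne0$,
$$|a+a'|^q+|a-a'|^q>2|a|^q+2|a'|^q.$$
The vector $V$ is symmetric and has nonsingular covariance. Hence $\mathcal D_q>0$ and $\mathcal G_q>0$.

Now take the operators $P_z$ and the law $\pi_0$ of Section 3 for $p=q$. On $S$, equation (28) reads
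$$(1-P_{z-q})(\mathcal M_z/H_q)=\mathcal G_z/H_q .$$
By (9) and (10), the function
$$\mathcal M_z(k)-\frac{C_1H_q(k)}{q-z},\qquad C_1=\frac{\pi_0(\mathcal G_q/H_q)}{\lambda'(q)}>0,$$
extends holomorphically across the whole line $\Re z=q$.

We use the Wiener–Ikehara theorem [Ko, Chapter III] in the following form. Let $\Xi$ be nondecreasing, and let $\int_1^\infty R^{-s}d\Xi(R)$ converge for $\Re s>1$. If its difference with $C/(s-1)$ extends continuously to $\Re s=1$, then $\Xi(R)\sim CR$.

Since $\mathcal M_z(k)=z\int_0^\infty\rho^{z-1}\mathbb P(|k\cdot V|>\rho)\,d\rho$, the theorem applies with $s=q+1-z$. It gives
$$\int_1^R\rho^q\,\mathbb P(|k\cdot V|>\rho)\,d\rho\sim\frac{C_1H_q(k)}q\,R.$$
Apply this on $[R,(1+\varepsilon)R]$ and on $[(1-\varepsilon)R,R]$, and use the monotonicity of the tail. We obtain $R^q\,\mathbb P(|k\cdot V|>R)\to C_1H_q(k)/q$. ∎

## 7. Proof of Theorem 3

We return to the original units, so that $Bk=-Kk_1e_2$. Fix $p\in(\nu,1)$. In this section constants do not depend on $K$. The computations are made for $b_n$, uniformly in $n$, and pass to the limit.

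**Upper bound.** For $0<\varepsilon\le1$ let $G(k)=(k_1^2+\varepsilon^2|k|^2)^{p/2}$. Then
$$|Bk\cdot\nabla G|=\frac{pK\varepsilon^2|k_1k_2|}{k_1^2+\varepsilon^2|k|^2}\,G\le\tfrac12pK\varepsilon\,G.$$
The function $G$ is the $p$-th power of a norm, so $G(k^+)\le G(k)+G(k^-)$. Hence
$$\mathcal LG\le2\int b\,G(k^-)\le4s_p|k|^p\le4s_p\varepsilon^{-p}G.$$
It follows that
$$\lambda(p)\le\tfrac12pK\varepsilon+4s_p\varepsilon^{-p}. \tag{29}$$
For $K\ge1$, the choice $\varepsilon=K^{-1/(1+p)}$ gives $\lambda(p)\le C_pK^{p/(1+p)}$.

**Lower bound.** Every $g\in\mathcal C_p$ is subadditive, so $\mathcal Lg\ge0$. The flow preserves $\mathcal C_p$. Duhamel's formula therefore gives $T_tg\ge g\circ e^{tB}$ on this cone, and in particular for $g=|k|^p$.

Now take $g=|k_1|^p$, which is invariant under the flow. Since $p<1$, the quantity $|k_1^+|^p+|k_1^-|^p-|k_1|^p$ is positive for almost every $\sigma$. By $b\ge b_0$ and compactness, $\mathcal Lg\ge c|k|^p$. Thus
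$$T_tg=g+\int_0^tT_s\mathcal Lg\,ds\ge c\int_0^t|k_2-Ksk_1|^p\,ds\ge c'K^pt^{1+p}g .$$
The last step uses that $|k_2-Ksk_1|\ge Kt|k_1|/4$ on at least half of $[0,t]$. Choose $t$ with $c'K^pt^{1+p}=e$ and iterate. This gives $\lambda(p)\ge1/t=c_pK^{p/(1+p)}$.

**Conclusion.** If $\nu<p<p'<1$, the two bounds give $\mu(p)<\mu(p')$ for large $K$, and so $p_*<p'$. Hence $p_*\to\nu$.

For large $K$ we have $0<\beta\le\mu(p)$ for every $p\in(\nu,1)$, which gives the first bound on $\beta$. If $b$ is integrable, take $p=1/\log K$ and $\varepsilon=1/K$ in (29) to get $\beta=O(\log K)$.

If $K<|\ell(4)|/8$, then (3) gives $\mu(4)\le\ell(4)/4+K<-K\le\mu(2)$. So $p_*>2$.

Finally, sub- and supermultiplicativity, together with the existence of $H_p$, give for every $p>\nu$
$$\lambda(p)=\inf_{t>0}\frac1t\log\max_ST_t|\cdot|^p=\sup_{t>0}\frac1t\log\min_ST_t|\cdot|^p .$$
By Lemma 1(a), $\lambda(p)$ is therefore continuous in $K$. Since $\lambda$ is convex and differentiable in $p$, the derivative $\lambda'(2)$ is continuous in $K$ as well. The quantity $2\lambda'(2)-\lambda(2)$ is negative for small $K$ and positive for large $K$. It vanishes at some $K$, and there $p_*=2$. ∎
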